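\documentclass[12pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{enumerate}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Ss}{\mathcal{S}}
\newcommand{\scalar}[2]{\langle #1, #2 \rangle}
\newcommand{\norm}[1]{\Vert #1 \Vert}
\newcommand{\cov}{\operatorname{cov}}
\newcommand{\Sup}{\operatorname{Sup}}
\newcommand{\dist}{\operatorname{dist}}

\title{Random groups and property (T): the critical density and the critical window}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
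We prove that random groups in the Gromov density model have property (T) at density exactly $1/4$, the case left open by Oppenheim's theorem for $d>1/4$. We also locate the transition up to a polynomial factor. With $n$ generators and $N$ relators of length $l$, property (T) holds with overwhelming probability if $N\geq C_n(2n-1)^{l/4}/l$ and fails if $N\leq (2n-1)^{l/4}/l^{K}$, where $K$ is an absolute constant. The same methods determine the threshold density in the $k$-gonal model for every $k\not\equiv 1 \pmod 4$. In the square model it equals $3/8$.
\end{abstract}

\section{Introduction}\label{ch1}

This paper is concerned with the number of random relators needed to force Kazhdan's property (T).

In Gromov's density model \cite{gromov} one fixes $n$ generators, imposes $(2n-1)^{dl}$ random relators of length $l$ and lets $l$ grow. For $d<\frac12$ the resulting group is typically infinite and hyperbolic. \.Zuk's work \cite{zuk}, completed by Kotowski and Kotowski \cite{kk}, shows that it has property (T) when $d>\frac13$ and $3$ divides $l$. Ashcroft \cite{ash23} removed the divisibility assumption.

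In the opposite direction, property (T) was ruled out for $d<\frac15$ by Ollivier and Wise \cite{ow}, for $d<\frac5{24}$ by Mackay and Przytycki \cite{mp}, for $d<\frac3{14}$ by Montee \cite{montee}, and for $d<\frac14$ in a preprint of Ashcroft \cite{ash22}. Recently Oppenheim \cite{opp} proved property (T) for all $d>\frac14$, and noted that the behaviour at $d=\frac14$ remained open.

Our main result settles this case and shows that the transition takes place slightly below it.

\begin{theoremalph}\label{th:A}
There is an absolute constant $K$ such that the following holds for every $n\geq2$, with overwhelming probability as $l\to\infty$. Let $\Gamma$ be a random group with $n$ generators and $N=N(l)$ relators of length $l$.
\begin{enumerate}[a)]
\item If $N\geq 10^7n^3\,(2n-1)^{l/4}/l$, then $\Gamma$ has property \emph{(T)}.
\item If $N\leq (2n-1)^{l/4}/l^{K}$, then $\Gamma$ does not have property \emph{(T)}.
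\end{enumerate}
In particular, a random group at density $d$ has property \emph{(T)} with overwhelming probability if and only if $d\geq\frac14$.
\end{theoremalph}

In terms of density, the transition occurs at $\frac14-\Theta(\frac{\log l}{l})$. Neither part uses the results of \cite{opp} or \cite{ash22}, so we also obtain a new proof that property (T) fails for $d<\frac14$.

Our methods apply as well to the \emph{$k$-gonal model}, in which the relators have fixed length $k$ and the number of generators grows. The threshold is known to be $\frac13$ for $k=3$ \cite{zuk,kk,als} and for $k=6$ \cite{bent}. For $k=4$, property (T) fails below $\frac38$ by a theorem of Odrzyg\'o\'zd\'z \cite{bent}, and holds above $\frac5{12}$ by a recent theorem of Orlef and Odrzyg\'o\'zd\'z \cite{oo}. For general $k$, Ashcroft gives the lower bound $\lfloor k/2\rfloor/2k$ in \cite{ash22} and the upper bound $\lceil k/3\rceil/k$ for $k\geq 8$ in \cite{ash23}.

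\begin{theoremalph}\label{th:B}
Let $k\geq3$ and $d_k=\frac{\lfloor k/2\rfloor+1}{2k}$. With overwhelming probability, a random group in the $k$-gonal model at density $d$
\begin{enumerate}[a)]
\item has property \emph{(T)} if $k\not\equiv1\pmod4$ and $d>d_k$, or if $k\equiv1\pmod4$ and $d>\frac{5k+11}{20k}$;
\item does not have property \emph{(T)} if $d<d_k$.
\end{enumerate}
\end{theoremalph}

Thus $d_k$ is the exact threshold for $k\not\equiv1\pmod 4$, and in particular $d_4=\frac38$. We do not determine the threshold for $k\equiv 1\pmod 4$, nor the exact power of $l$ in Theorem \ref{th:A}.

Section \ref{ch2} fixes the models, collects the results we quote and outlines the arguments. Part a) of both theorems is proved in Section \ref{ch3}, and part b) in Section \ref{ch4}. These two sections are independent of each other.

\section{Preliminary notions}\label{ch2}

\subsection{Models of random groups}

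Throughout, $n\geq2$, $l\geq3$ and $q=2n-1$. We write $\Ss$ for the set of $2n$ letters $s_1^{\pm1},\dots,s_n^{\pm1}$.

\begin{definition}
A {\bf random group} with $N\geq1$ relators of length $l$ is $\Gamma=\langle s_1,\dots,s_n\mid r_1,\dots,r_N\rangle$, where the $r_i$ are independent, uniformly random, cyclically reduced words of length $l$. It has {\bf density} $d$ if $N=\lfloor q^{dl}\rfloor$. In the {\bf Gromov model} $n$ is fixed and $l\to\infty$. In the {\bf $k$-gonal model} $l=k$ is fixed and $n\to\infty$. An event holds {\bf with overwhelming probability} (w.o.p.) if its probability tends to $1$.
\end{definition}

The law of a relator is invariant under cyclic shifts. We compare it with the law of a uniformly random reduced word, whose letters form a Markov chain.

\begin{remark}\label{rem:laws}
The law of a relator is at most twice the uniform law on reduced words of length $l$. For $p<l$, the law of its first $p$ letters is $1+O(q^{p-l})$ times the uniform law on reduced words of length $p$.
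\end{remark}

\begin{proof}
A random reduced word is cyclically reduced with probability at least $1-1/q$, which gives the first claim. The matrix $(\mathbf 1_{s'\neq s^{-1}})_{s,s'\in\Ss}$ is symmetric, with eigenvalue $q$ on constants and eigenvalues $\pm1$ on their orthogonal complement. The number of cyclically reduced completions of a reduced prefix of length $p$ is an entry of its $(l-p+1)$-st power. It is therefore within $1$ of $q^{l-p+1}/2n$.
\end{proof}

\subsection{Property (T)}

Let $\pi$ be an orthogonal representation of $\Gamma$ on a real Hilbert space. A {\bf cocycle} is a map $b$ from $\Gamma$ to this space with $b(gh)=b(g)+\pi(g)b(h)$. In particular $b(s^{-1})=-\pi(s)^{-1}b(s)$. A cocycle is {\bf harmonic} if $\sum_{s\in\Ss}b(s)=0$.

\begin{theorem}[{\cite[Theorem 2.12.4]{bhv}, \cite{shalom}; see also \cite{ozawa}}]\label{th:harmonic}
If $\Gamma$ has property \emph{(T)}, then all its cocycles are bounded. If it does not, then it has a nonzero harmonic cocycle for some orthogonal representation.
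\end{theorem}

Property (T) passes to quotients, so it is preserved when relators are added.

\subsection{The Cayley complex}

Let $X$ be the Cayley complex of the presentation. It has one $2$-cell (a {\bf cell}, for short) for each pair consisting of an element of $\Gamma$ and an index $i\leq N$. The group acts freely on cells. Distances are measured in the $1$-skeleton, whose edges have length $1$.

\begin{definition}
The presentation is {\bf tame} if $X$ is contractible and every reduced van Kampen diagram $D$ with $|D|\geq1$ cells satisfies $|\partial D|>l|D|/4$.
\end{definition}

At density $d<\frac12$ and for any $\varepsilon>0$, w.o.p.\ every reduced diagram satisfies $|\partial D|\geq(1-2d-\varepsilon)l|D|$. This is \cite[Theorem 2]{oll07} in the Gromov model; for the $k$-gonal model see \cite{square,ard}. Moreover, w.o.p.\ no relator is a proper power or a cyclic shift of another relator or of its inverse. There are then no reduced spherical diagrams, and $X$ is contractible. All of this is inherited by subsets of the relators, so we have:

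\begin{theorem}\label{th:tame}
Fix $d<\frac38$. In either model, if $N\leq q^{dl}$, then w.o.p.\ the presentation is tame.
\end{theorem}

\begin{lemma}\label{lm:tame}
A tame presentation has the following properties.
\begin{enumerate}[a)]
\item Every mod $2$ cycle $z$ in the $1$-skeleton is the boundary of a unique finite set $\beta$ of cells, and $|\beta|\leq4|z|/l$.
\item The boundary of each cell is embedded, and $s_1$ has infinite order.
\item The $1$-skeleton is $\delta$-hyperbolic with $\delta\leq Al$, for an absolute constant $A$.
\item Every finite subgraph $G$ has first Betti number $b_1(G)\leq4|E(G)|/l$.
\end{enumerate}
\end{lemma}

\begin{proof}
a) Decompose $z$ into edge-disjoint embedded loops and fill each with a reduced diagram. The filling is unique because $H_2(X;\mathbb F_2)=0$.

b) An embedded loop bounds a reduced disc diagram. If the diagram has one cell, the loop has length $l$. Otherwise it has length greater than $l/2$. A cell boundary passing twice through a vertex would contain an embedded loop of length at most $l/2$, so this does not happen. Also $s_1\neq1$, and $\Gamma$ is torsion-free because $X$ is contractible.

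c) This is the usual passage from a linear isoperimetric inequality to hyperbolicity \cite[III.H.2.9]{bh}, applied to the metric rescaled by $1/l$. Compare \cite[Corollary 3]{oll07}.

d) The fillings of the cycles of $G$ form a vector space of dimension $b_1(G)$ over $\mathbb F_2$. The sum of a basis in reduced echelon form contains at least $b_1(G)$ cells, and its boundary lies in $G$. Now apply a).
\end{proof}

\subsection{Proofs of main theorems -- outline}

The increments of a harmonic cocycle along a relator sum to zero, so they must be correlated. Two increments are at cyclic distance at most $l/2$, and their correlation is a bilinear form in two words of length at most about $l/4$. The use of harmonic cocycles together with words of length $l/4$ is due to Oppenheim \cite{opp}, who works with spectral gaps of graphs of exponentially large degree.

We go further by working with single letters and with all $l$ cyclic shifts of each relator. The increments are then bounded, so Grothendieck's inequality can replace the spectral gap, much as it does for sparse random graphs in \cite{gv}. Harmonicity turns the $l$ dependent shifts into a martingale, which gains the factor $l$ in Theorem \ref{th:A}. In the $k$-gonal model we also use small complexes glued from several relators, an idea that appears in a different form in \cite{oo}.

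To disprove property (T) we construct walls. Ollivier and Wise \cite{ow} join antipodal points in every cell, and their walls cross themselves above density $\frac15$. In \cite{mp,montee,bent} this is repaired by bending the walls inside certain small complexes. We give a general rule. Each cell has a canonical finite \emph{support}, and inclusion of supports orders the cells. In each cell we set aside the points that are already joined within its support, and pair the remaining ones antipodally.

The rule works provided that, in any set of polynomially many cells, on average at most half of the boundary of a cell is shared with other cells. This is a version of the non-planar isoperimetric inequality of Odrzyg\'o\'zd\'z (see \cite{bent,mp}). We prove it by Ollivier's method of ordering relators by multiplicity \cite{oll05}, with an additional argument that reduces the error per cell to $O(\log l)$.

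\section{Proofs of main theorems -- property (T)}\label{ch3}

\subsection{From harmonic cocycles to counting subwords}

For a reduced word $w$, let $\#w$ be the number of its occurrences in the cyclic words $r_1,\dots,r_N$. Let $1\leq h\leq l/2$. For a reduced word $w$ of length $h+1$, let $w^-$ be $w$ without its last letter. Write $w=uv$ with $|v|=\lfloor(h+1)/2\rfloor$, and put
\[
\nu_h(w)=\frac1{Nl}\Big(\#w-\frac1q\,\#w^-\Big),\qquad
D_h=\max_{\varphi,\psi}\Big|\sum_{w=uv}\nu_h(w)\varphi(u)\psi(v)\Big|.
\]
The maximum is over all functions $\varphi,\psi$ with values $\pm1$.

\begin{proposition}\label{pr:criterion}
If $\#s\geq Nl/4n$ for every letter $s$, and $\sum_{1\leq h\leq l/2}D_h<\frac1{24n}$, then $\Gamma$ has property \emph{(T)}.
\end{proposition}

\begin{proof}
Suppose not, and take a harmonic cocycle $b$ with $\max_{s\in\Ss}\norm{b(s)}=1$. For a word $w=w_0\dots w_h$ put
\[
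\chi(w)=\scalar{b(w_0)}{\pi(w_0\dots w_{h-1})b(w_h)},
\]
and let $\rho_h=\frac1{Nl}\sum_{|w|=h+1}\#w\cdot\chi(w)$. Then $\rho_0\geq1/4n$.

Write a relator as $r=y_1\dots y_l$, extend it periodically, and let $\xi_i=\pi(y_1\dots y_{i-1})b(y_i)$. Since $r=1$ in $\Gamma$, we have $\xi_{i+l}=\xi_i$ and $\xi_1+\dots+\xi_l=0$. Moreover $\scalar{\xi_i}{\xi_{i+h}}=\chi(y_i\dots y_{i+h})$. Expanding $\norm{\xi_1+\dots+\xi_l}^2$ and averaging over the relators gives
\begin{equation}\label{eq:zero}
0=\rho_0+\sum_{1\leq h\leq l/2}c_h\rho_h,\qquad c_h\in\{1,2\}.
\end{equation}

By harmonicity, $\sum_{s'\neq s^{-1}}\pi(s)b(s')=-\pi(s)b(s^{-1})=b(s)$. Hence the sum of $\chi$ over the $q$ reduced one-letter extensions of a word equals the value of $\chi$ on that word. It follows that
\[
e_h:=\rho_h-\frac{\rho_{h-1}}q=\sum_{|w|=h+1}\nu_h(w)\chi(w).
\]
For $w=uv$ we have $\chi(w)=\scalar{F(u)}{G(v)}$, where
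\begin{equation}\label{eq:FG}
F(u)=\pi(u)^{-1}b(\text{first letter of }u),\qquad G(v)=\pi(v^-)b(\text{last letter of }v).
\end{equation}
These vectors lie in the unit ball. Grothendieck's inequality \cite{pisier} says that the maximum of a real bilinear form over such vectors is at most twice its maximum over signs. Thus $|e_h|\leq2D_h$.

Solving the recursion gives $\rho_h\geq-\sum_{i=1}^{h}q^{i-h}|e_i|$. Since $q\geq3$, the right hand side of \eqref{eq:zero} is at least $\rho_0-3\sum_h|e_h|\geq\frac1{4n}-6\sum_hD_h>0$. This is a contradiction.
\end{proof}

\subsection{Application to the Gromov model}

\begin{proof}[Proof of Theorem \ref{th:A} a)]
The first assumption of Proposition \ref{pr:criterion} holds w.o.p.\ by the law of large numbers. To check the second, fix $h,\varphi,\psi$. For a relator $r$ and a position $i\in\mathbb Z/l$, consider the cyclic subword $uv$ of length $h+1$ ending at $i$. Let $\Delta(r,i)$ be $\varphi(u)\psi(v)$ minus its average over the $q$ possible choices of the last letter. Then $|\Delta(r,i)|\leq2$, and
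\[
\sum_w\nu_h(w)\varphi(u)\psi(v)=\frac1{Nl}\sum_{r,i}\Delta(r,i).
\]

Divide $\mathbb Z/l$ into three arcs of size at most $\lceil l/3\rceil$, and fix one of them. For large $l$, the terms with $i$ in this arc depend only on a subword of $r$ of length at most $0.9\,l$. By Remark \ref{rem:laws}, the joint law of these $N$ subwords is at most $(1+l^{-4})^N$ times the law of $N$ independent uniform reduced words. Under the latter law, the terms form a martingale difference sequence when the letters are revealed from left to right, one word after another. By Azuma's inequality, their sum exceeds $xNl$ in absolute value with probability at most $2\exp(Nl^{-4}-x^2Nl/8)$.

There are at most $2nq^{h/2}$ choices for each of $u$ and $v$, hence at most $\exp(4nq^{h/2})$ pairs $(\varphi,\psi)$. Define $x_h>0$ by
\[
x_h^2=\frac{32nq^{h/2}}{Nl}+\frac8N+\frac8{l^5}.
\]
A union bound gives $\mathbb P(D_h>3x_h)\leq6e^{-l}$, so w.o.p.\ $D_h\leq3x_h$ for all $h$. Finally, $\sum_{h\leq l/2}q^{h/4}\leq5q^{l/8}$ and $Nl\geq10^7n^3q^{l/4}$. Therefore
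\[
\sum_hD_h\leq15\sqrt{\frac{32nq^{l/4}}{Nl}}+o(1)\leq\frac3{100n}+o(1)<\frac1{24n}.\qedhere
\]
\end{proof}

\subsection{Application to the $k$-gonal model}

Let $j=\lfloor(k+2)/4\rfloor$. Put $t=1$ if $k\equiv2,3$, $t=2$ if $k\equiv0$, and $t=5$ if $k\equiv1\pmod4$. In all cases, the assumption of Theorem \ref{th:B} a) reads
\[
kd=j+1-\frac1t+\varepsilon,\qquad\varepsilon>0.
\]
By discarding relators we may assume $\varepsilon<1/t$.

Let $\Theta$ be the graph formed by $t$ oriented $k$-gons, with edges numbered $1,\dots,k$, whose first $j+1$ edges are identified. A {\bf labelling} assigns a letter to each edge of $\Theta$. It is {\bf admissible} if every polygon reads a cyclically reduced word.

Keep only the first $N'$ relators, where $N'$ is an independent Poisson variable with mean $N/2$; w.o.p.\ $N'\leq N$. For each reduced word of length $j+1$ which is a prefix of at least $t$ of these relators, {\bf select} the labelling given by the first $t$ of them. The selections for different prefixes are independent. The number of relators with a given prefix is Poisson with mean of order $q^{\varepsilon-1/t}$. So the expected number $P$ of selected labellings is of order $q^{j+t\varepsilon}$. By Remark \ref{rem:laws}, all admissible labellings have the same probability of being selected, up to a uniform factor $1+o(1)$.

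A selected labelling maps the vertices of $\Theta$ to $\Gamma$, with the initial vertex going to $1$. Given a cocycle $b$ and an oriented edge $e$ of $\Theta$, let $\xi_e$ be the increment of $b$ along $e$, regarded as a function of the selected labelling. On such functions we use the inner product $[\xi,\xi']=\frac1P\sum\scalar{\xi}{\xi'}$, the sum being over selected labellings.

\begin{lemma}\label{lm:orth}
W.o.p.\ the following holds, uniformly over harmonic cocycles with $\frac1{2n}\sum_s\norm{b(s)}^2=1$. If $e_1,\dots,e_p$ is a path of $p\leq2j$ distinct edges of $\Theta$, then $[\xi_{e_1},\xi_{e_p}]$ equals $1+o(1)$ for $p=1$, and $o(1)$ for $p\geq2$.
\end{lemma}

\begin{proof}
If $p\geq2$, write the word read along the path as $uv$ with $1\leq|u|,|v|\leq j$, and define $F,G$ by \eqref{eq:FG}. If $p=1$, let $u=v$ be the label of the edge and $F=G=b$. In both cases $\scalar{\xi_{e_1}}{\xi_{e_p}}=\scalar{F(u)}{G(v)}$. Let $U,V$ be the sets of all words of lengths $|u|,|v|$, not necessarily reduced. The functions $\norm F^2$ and $\norm G^2$ have mean $1$ on $U$ and $V$.

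Let $Z_{uv}$ be the number of selected labellings giving the pair $(u,v)$. The matrix $Z$ is a sum of independent random matrices, each of which is zero or a matrix unit. Its expected row sums are $O(P/|U|)$, and its expected column sums are $O(P/|V|)$. Since $|U|,|V|\leq(2n)^j$, the matrix Bernstein inequality \cite[Theorem 1.6]{tropp} gives w.o.p.
\[
\norm{Z-\mathbb EZ}=O\left(\sqrt{\frac{P\log n}{\min(|U|,|V|)}}+\log n\right)=o\left(\frac P{\sqrt{|U||V|}}\right).
\]
So replacing $Z$ by $\mathbb EZ$ changes $[\xi_{e_1},\xi_{e_p}]=\frac1P\sum Z_{uv}\scalar{F(u)}{G(v)}$ by $o(1)$.

The resulting expression is the mean of $\scalar{F(u)}{G(v)}$ for a nearly uniform admissible labelling. It changes by $o(1)$ if we average uniformly over all labellings instead. Indeed, $|\scalar FG|\leq\frac12(\norm F^2+\norm G^2)$, each of these norms depends on the label of a single edge, and given that label the labelling is inadmissible with probability $O(1/n)$. For a uniform labelling the letters are independent. The mean is then $1$ if $p=1$, and $0$ by harmonicity if $p\geq2$.
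\end{proof}

\begin{proof}[Proof of Theorem \ref{th:B} a)]
Suppose that the conclusion of Lemma \ref{lm:orth} holds and that $\Gamma$ has a normalized harmonic cocycle. Let $\xi_1,\dots,\xi_k$ be the increments around one polygon of $\Theta$. They sum to zero, and those at cyclic distance less than $2j$ are orthonormal up to $o(1)$.

If $k\equiv2,3\pmod4$, this covers all pairs. Then $0=\sum_{i,i'}[\xi_i,\xi_{i'}]=k+o(1)$, which is false for large $n$.

If $k=4j$, taking the product of the sum with $\xi_1$ gives $[\xi_1,\xi_{2j+1}]=-1+o(1)$.

If $k=4j+1$, put $c_i=[\xi_i,\xi_{i+2j}]$. Taking the product with $\xi_i$ gives $c_i+\frac12=-(c_{i-2j}+\frac12)+o(1)$. As $k$ is odd, iterating this $k$ times gives $[\xi_1,\xi_{2j+1}]=-\frac12+o(1)$.

In the last two cases, $\xi_1$ is common to all $t$ polygons. The edges numbered $2j+1$ in two different polygons are the end edges of a path of $2j$ edges, so the $t$ vectors $\xi_{2j+1}$ are orthonormal up to $o(1)$. Bessel's inequality gives $2\leq1+o(1)$ when $k=4j$, and $\frac54\leq1+o(1)$ when $k=4j+1$. Both are false for large $n$. By Theorem \ref{th:harmonic}, $\Gamma$ has property (T).
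\end{proof}

\section{Proofs of main theorems -- walls}\label{ch4}

\subsection{Sparse presentations}

Consider a tame presentation and put $m=\lfloor l/2\rfloor+1$. Let $a=s_1$, and let $\Lambda$ be the line through the vertices $a^i$, $i\in\mathbb Z$. It is embedded by Lemma \ref{lm:tame} b). A {\bf segment} is a finite edge path in $\Lambda$ without backtracking, possibly empty.

\begin{definition}
Let $Y$ be a finite set of cells and $\lambda$ a segment. We write $\cov(Y,\lambda)$ for the number of pairs $(f,e)$ such that $f\in Y$, $e$ is an edge of $f$, and $e$ lies on another cell of $Y$ or on $\lambda$. The presentation is {\bf $(\eta,B)$-sparse} if
\[
\cov(Y,\lambda)\leq(m-\eta)|Y|\qquad\text{whenever }|Y|\leq B\text{ and }|\lambda|\leq2l|Y|.
\]
\end{definition}

\begin{theorem}\label{th:walls}
There is an absolute constant $K_0$ with the following property. If $0<\eta\leq1$ and a tame presentation is $(\eta,B)$-sparse for some $B\geq(l/\eta)^{K_0}$, then $\Gamma$ does not have property \emph{(T)}.
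\end{theorem}

We prove this deterministic statement in the next two subsections. First we fix the constants. Let $T=l/\eta\geq3$, and let $\delta\leq Al$ be a hyperbolicity constant both for thin triangles and for Gromov products. For an integer $\sigma\geq1$ put
\[
R_0=l+1+\delta\log_2(4\sigma l),\qquad R_1=R_0+8Tl(R_0+1).
\]
Since $R_1=O(T^3\log(\sigma T))$, we can take $\sigma=\lceil T^{K_1}\rceil$, with $K_1$ absolute, such that
\begin{equation}\label{eq:sigma}
\frac\sigma{4T}-2>2R_1+2\delta+l.
\end{equation}
We choose $K_0$ so that $B\geq50T\sigma$.

\subsection{From supports to chords}

Call a cell $f\in Y$ {\bf heavy} in $Y$ if at least $m$ of its edges lie on other cells of $Y$. A heavy cell stays heavy when $Y$ is enlarged. By sparseness, every nonempty set of at most $B$ cells contains a cell that is not heavy in it.

\begin{definition}
A {\bf support} of a cell $f$ is a set $Y\ni f$ of at most $B$ cells in which every cell other than $f$ is heavy.
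\end{definition}

\begin{lemma}\label{lm:support}
Every cell $f$ has a largest support $\Sup(f)$, and $|\Sup(f)|\leq T$. If $g\in\Sup(f)$ and $g\neq f$, then $\Sup(g)\subseteq\Sup(f)\setminus\{f\}$.
\end{lemma}

\begin{proof}
The set $\{f\}$ is a support. Any support $Y$ satisfies $m(|Y|-1)\leq(m-\eta)|Y|$, so $|Y|\leq m/\eta\leq T$. As $2T\leq B$, the union of two supports of $f$ is again a support, and so there is a largest one.

If $g\in\Sup(f)\setminus\{f\}$, then $\Sup(f)\cup\Sup(g)$ is a support of $f$. Hence $\Sup(g)\subseteq\Sup(f)$. If $f$ belonged to $\Sup(g)$, then all cells of $\Sup(f)$ would be heavy in it, which is impossible.
\end{proof}

Place two {\bf marks} on each edge, at distance $\frac14$ from its ends. Each cell carries $2l$ marks. We define the {\bf chords} of a cell $f$, which are disjoint pairs of its marks, by induction on $|\Sup(f)|$.

By Lemma \ref{lm:support}, the chords of the cells in $\Sup(f)\setminus\{f\}$ are already defined. Call two marks of $f$ {\bf $f$-equivalent} if they are equal or joined by a chain of these chords. Choose one mark from each equivalence class of odd size, and let $O(f)$ be the set of chosen marks. Its size is even, because $2l$ is even. The chords of $f$ pair each element of $O(f)$ with the element opposite to it in the cyclic order on $O(f)$. Since $\Gamma$ acts freely on cells, all the choices can be made equivariantly.

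We say that a path {\bf touches} an edge if it contains a nondegenerate subinterval of that edge.

\begin{lemma}\label{lm:chord}
Let $I$ be either of the two arcs of $\partial f$ joining the ends of a chord of $f$. Then at least $m$ edges of $f$ are touched by $I$ or lie on a cell of $\Sup(f)\setminus\{f\}$.
\end{lemma}

\begin{proof}
The arc $I$ contains $|O(f)|/2+1$ marks of $O(f)$, counting its ends. A mark of $f$ outside $O(f)$ is $f$-equivalent to another mark, so it lies on a cell of $\Sup(f)\setminus\{f\}$. The edges in question therefore carry at least $|O(f)|/2+1+(2l-|O(f)|)\geq l+1$ marks. So there are at least $\lceil(l+1)/2\rceil=m$ of them.
\end{proof}

\begin{definition}
A {\bf wall} is a class of the equivalence relation on marks generated by all chords. A {\bf wall path} is a sequence of distinct marks $x_0,\dots,x_M$, $M\geq0$, together with cells $f_1,\dots,f_M$ such that $\{x_{i-1},x_i\}$ is a chord of $f_i$. It is {\bf plain} if the cells $f_i$ are distinct.
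\end{definition}

\begin{remark}\label{rem:even}
Every wall has an even number of marks on every cell.
\end{remark}

\begin{proof}
The marks of the wall on $f$ form a union of $f$-equivalence classes. The odd classes among them are matched in pairs by chords of $f$.
\end{proof}

\subsection{From chords to an unbounded cocycle}

The next lemma says that closing up a plain wall path produces a set of cells that are all heavy, once the closing path is counted as shared. We regard paths as edge paths in the $1$-skeleton subdivided at the marks.

\begin{lemma}\label{lm:closing}
Let $x_0,\dots,x_M$ be a plain wall path with cells $f_1,\dots,f_M$, and let $\gamma$ be a path from $x_M$ to $x_0$. There is a set of cells $Y\supseteq\{f_1,\dots,f_M\}$ with $|Y|\leq(T+4)M+4|\gamma|$ such that:
\begin{enumerate}[a)]
\item every cell of $Y$ has at least $m$ edges which lie on another cell of $Y$ or are touched by $\gamma$;
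\item every edge with a subinterval traversed exactly once by $\gamma$ lies on a cell of $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose an arc $I_i$ of $\partial f_i$ from $x_{i-1}$ to $x_i$. The mod $2$ cycle $\gamma+\sum I_i$ is the boundary of a set $\beta$ of at most $4M+4|\gamma|$ cells. For each $f_i\in\beta$, remove $f_i$ from $\beta$ and replace $I_i$ by the complementary arc. We obtain
\begin{equation}\label{eq:mod2}
\gamma+\sum_{i=1}^MI_i+\sum_{g\in\beta}\partial g=0\pmod2,
\end{equation}
where the cells $f_1,\dots,f_M$ and the cells of $\beta$ are pairwise distinct. Let $Y=\beta\cup\bigcup_i\Sup(f_i)$.

An interval occurring in one term of \eqref{eq:mod2} must occur in another term. This gives b). It also gives a) for the cells of $\beta$ and, together with Lemma \ref{lm:chord}, for the cells $f_i$. Every other cell of $Y$ is heavy in some $\Sup(f_i)$.
\end{proof}

A {\bf track} is a sequence of marks $p_0,\dots,p_Q$ which first runs through consecutive marks of $\Lambda$ in one direction and then follows a plain wall path. Either part may be trivial; in particular every plain wall path is a track. Consecutive points of a track are at distance at most $l$, and any subsequence of consecutive terms is again a track.

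\begin{lemma}\label{lm:local}
A track with $Q\leq4\sigma$ satisfies $\dist(p_0,p_Q)\geq\frac Q{4T}-2$.
\end{lemma}

\begin{proof}
Let the first part of the track span an interval of $\Lambda$ of length $L$, and let the second part have $M$ chords. Then $Q=2L+M$. Let $\lambda$ be the segment formed by the edges that the interval touches. Let $\alpha$ be a geodesic from $p_Q$ to $p_0$. It touches at most $E=\dist(p_0,p_Q)+2$ edges.

Apply Lemma \ref{lm:closing}, with $\gamma$ equal to $\alpha$ followed by the interval. As $|\gamma|\leq2Ql$, we have $|Y|\leq11TQ\leq B$. By part b), $L\leq|\lambda|\leq l|Y|+E$.

We claim that $|Y|\leq E/\eta$. This is clear if $E\geq l|Y|$. Otherwise $|\lambda|\leq2l|Y|$, so sparseness applies. Among the pairs $(f,e)$ provided by part a), those not counted in $\cov(Y,\lambda)$ have $e$ touched by $\alpha$ and lying on just one cell of $Y$. There are at most $E$ such pairs. Thus $m|Y|-E\leq(m-\eta)|Y|$, which proves the claim.

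Since $M\leq|Y|$, we get $Q/2\leq M+L\leq(l+1)|Y|+E\leq2TE$.
\end{proof}

We now pass from local to global by a standard argument, which we include because we need polynomial constants.

\begin{lemma}\label{lm:global}
A track with $\dist(p_0,p_Q)\leq l$ has $Q<2\sigma$.
\end{lemma}

\begin{proof}
Suppose that $Q\geq2\sigma$. Choose indices $0=i_0<\dots<i_h=Q$ with gaps between $\sigma$ and $2\sigma$, and put $y_k=p_{i_k}$. By Lemma \ref{lm:local} and \eqref{eq:sigma}, $\dist(y_k,y_{k+1})>2R_1+2\delta+l$.

In a $\delta$-hyperbolic space, a geodesic stays within $\delta\log_2L+1$ of any path of length $L\geq1$ with the same ends \cite[III.H.1.6]{bh}. So each point of a geodesic $[y_{k-1},y_{k+1}]$ is within $R_0$ of some $p_i$ with $i_{k-1}\leq i\leq i_{k+1}$. By connectedness, some point of the geodesic is within $R_0$ of both $p_i$ and $p_{i'}$, where $i_{k-1}\leq i\leq i_k\leq i'\leq i_{k+1}$. Lemma \ref{lm:local} gives $i'-i\leq8T(R_0+1)$. Hence $y_k$ is within $R_1$ of the geodesic, and the Gromov product satisfies $(y_{k-1}|y_{k+1})_{y_k}\leq R_1$.

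By induction, $(y_0|y_{k+1})_{y_k}\leq R_1+\delta$. Indeed, the previous step gives
\[
(y_0|y_{k-1})_{y_k}=\dist(y_{k-1},y_k)-(y_0|y_k)_{y_{k-1}}>R_1+\delta,
\]
while hyperbolicity gives $\min\{(y_0|y_{k-1})_{y_k},(y_0|y_{k+1})_{y_k}\}\leq R_1+\delta$. It follows that $\dist(y_0,y_{k+1})>\dist(y_0,y_k)+l$ for every $k$. This contradicts $\dist(y_0,y_h)\leq l$.
\end{proof}

\begin{lemma}\label{lm:plain}
Every wall path is plain.
\end{lemma}

\begin{proof}
Suppose that $f_i=f_j=f$ with $i<j$, and take $j-i$ minimal. The chords of $f$ are disjoint, so $j>i+1$. The wall path $x_i,\dots,x_{j-1}$ is plain, does not use $f$, and joins two distinct elements of $O(f)$. By Lemma \ref{lm:global} it has fewer than $2\sigma$ chords.

Close it up by an arc of $\partial f$, and let $Y$ be the set given by Lemma \ref{lm:closing}. Then $Y\cup\{f\}$ has at most $B$ cells, and all of them except possibly $f$ are heavy in it. So it is a support of $f$, and $f_{i+1},\dots,f_{j-1}\in\Sup(f)\setminus\{f\}$. Hence $x_i$ and $x_{j-1}$ are $f$-equivalent. But $O(f)$ contains at most one mark from each class.
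\end{proof}

\begin{lemma}\label{lm:line}
Distinct marks of $\Lambda$ belong to distinct walls.
\end{lemma}

\begin{proof}
Otherwise there is a wall path $x_0,\dots,x_M$ with $M\geq1$ and both ends on $\Lambda$. It is plain by Lemma \ref{lm:plain}. Let $\gamma$ be the interval of $\Lambda$ from $x_M$ to $x_0$, and let $\lambda$ be the segment formed by the edges it touches. The marks of $\gamma$ followed by the wall path form a closed track, which has $Q<2\sigma$ by Lemma \ref{lm:global}. Lemma \ref{lm:closing} now gives a nonempty set $Y$ with $|Y|\leq B$, $|\lambda|\leq l|Y|$ and $\cov(Y,\lambda)\geq m|Y|$. This contradicts sparseness.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:walls}]
Let $W$ be a wall. By Remark \ref{rem:even} and the simple connectivity of $X$, the parity of the number of marks of $W$ crossed by an edge path depends only on the ends of the path. Thus $W$ divides $\Gamma$ into at most two \emph{sides}. The group permutes the set $\Omega$ of pairs consisting of a wall and one of its sides.

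Let $\mathbf 1_g$ be the indicator function of the set of pairs whose side contains $g$, and put $b(g)=\mathbf 1_g-\mathbf 1_1$. At most $2\dist(1,g)$ walls separate $1$ from $g$, so $b$ is a cocycle with values in $\ell^2(\Omega)$. By Lemma \ref{lm:line}, exactly $2L$ walls separate $1$ from $a^L$, so $\norm{b(a^L)}^2=4L$. The cocycle is unbounded, and Theorem \ref{th:harmonic} applies.
\end{proof}

\subsection{Random presentations are sparse}

Let $B\geq1$ be an integer, which may depend on $l$. Put
\[
\tau=l\log q,\qquad\kappa=\log_q(4Bl^3\tau).
\]
Note that $\tau\to\infty$ in both models.

\begin{proposition}\label{pr:sparse}
In either model the following holds w.o.p. If the presentation is tame, then
\[
\cov(Y,\lambda)\leq(2\log_qN+466\kappa)|Y|
\]
for all sets $Y$ of at most $B$ cells and all segments $\lambda$ with $|\lambda|\leq2l|Y|$.
\end{proposition}

The probabilistic part of the proof concerns only words. Consider $h\leq B$ cyclic words of length $l$. A {\bf link} of the $j$-th word is a requirement that a specified cyclic subword of it be equal to one of the following:
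\begin{itemize}
\item the power of $a$ of the same length, or its inverse;
\item a specified cyclic subword of the $j'$-th word, where $j'\leq j$, or its inverse.
\end{itemize}
Each word has at most $4Bl^3$ possible links. A {\bf pattern} consists of a number $h$ and, for each $j\leq h$, a list of $t_j\geq0$ links of the $j$-th word. It is {\bf realized} if all its links are satisfied by $r_{i_1},\dots,r_{i_h}$ for some distinct indices $i_1,\dots,i_h$.

Order the positions $(j,p)$, $1\leq p\leq l$, lexicographically. A position of the $j$-th word is {\bf forced} if a link of that word identifies its letter with $a^{\pm1}$, or with the letter at an earlier position or its inverse. Let $\phi_j$ be the number of forced positions of the $j$-th word, and define its {\bf cost} as
\begin{equation}\label{eq:cost}
c_j=\log_qN-\phi_j+(t_j+1)\kappa.
\end{equation}

\begin{lemma}\label{lm:pattern}
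W.o.p.\ every realized pattern satisfies $c_1+\dots+c_j\geq0$ for all $j\leq h$.
\end{lemma}

\begin{proof}
An initial part of a realized pattern is a realized pattern, so it suffices to treat $j=h$. Reveal the letters of $h$ independent uniform reduced words in order. Each forced letter takes its required value with conditional probability at most $1/q$. By Remark \ref{rem:laws}, a pattern is therefore realized with probability at most $(2N)^hq^{-\sum\phi_j}$. If $\sum c_j<0$, this is less than $\prod_j2q^{-(t_j+1)\kappa}$. The sum of these bounds over all patterns is at most
\[
\sum_{h\geq1}\Big(2q^{-\kappa}\sum_{t\geq0}\tau^{-t}\Big)^h=O(1/\tau).\qedhere
\]
\end{proof}

To apply the lemma, we must describe the overlaps in $Y$ using only $O(|Y|)$ links. Call a {\bf slot} a pair $(f,e)$ with $f\in Y$ and $e$ an edge of $f$, or a pair $(\lambda,e)$ with $e$ an edge of $\lambda$. We call $f$, respectively $\lambda$, the {\bf owner} of the slot.

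\begin{lemma}\label{lm:runs}
Suppose that the presentation is tame, $|Y|=M\geq1$ and $|\lambda|\leq2lM$. One can arrange the slots on each edge in a cyclic order, and find at most $116M$ paths, called {\bf runs}, with the following properties. Each run is a common subpath of two specified owners. Whenever two distinct slots are neighbours on an edge, this edge lies in a run specified by their two owners.
\end{lemma}

\begin{proof}
Let $G$ be the union of $\lambda$ and the boundaries of the cells of $Y$. Give each edge a weight equal to its number of slots. The total weight is at most $3lM$. Let $G_\mu$ be the subgraph formed by the edges of weight at least $\mu$. Choose a spanning forest of $G$ greedily, heaviest edges first, so that it restricts to a spanning forest of every $G_\mu$. By Lemma \ref{lm:tame} d), the number of slots on edges outside the forest is
\[
\sum_{\mu\geq1}b_1(G_\mu)\leq\frac4l\sum_{\mu\geq1}|E(G_\mu)|\leq12M.
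\]
On these edges choose the cyclic orders arbitrarily and use runs of length one. This takes at most $12M$ runs.

Deleting these slots cuts the cell boundaries and $\lambda$ into at most $12M+1\leq13M$ paths in the forest. Root each tree, and cut each path at its vertex nearest to the root. We obtain $P\leq26M$ paths, which we call \emph{strands}, each running monotonically towards a root.

We construct cyclic orders on the strands through each edge, working from the leaves to the roots. At a vertex $v$, take the cycles already constructed on the edges arriving from its children, and a one-element cycle for each strand starting at $v$. Merge them into a single cycle, two at a time, by exchanging the successors of two strands. Then delete the strands that end at $v$. The result is the cyclic order on the edge from $v$ to its parent.

Only $P$ cycles are ever created, so there are at most $P$ mergers, each changing two successors. There are $P$ deletions, each changing at most one successor. The strands are thus divided into at most $4P\leq104M$ intervals on which the successor is constant. The intervals on which a strand is not its own successor are the remaining runs.
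\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:sparse}]
Assume the conclusion of Lemma \ref{lm:pattern}, and let $M=|Y|\geq1$. Number the relators occurring in $Y$ so that the $j$-th one labels $\mu_j$ cells, with $\mu_1\geq\dots\geq\mu_h\geq1$. A slot of a cell has \emph{rank} $(j,p)$ if it is the $p$-th position of a cell labelled by the $j$-th relator. Slots of $\lambda$ are given a rank lower than all of these. A cell is determined by its relator, one of its edges and the position of that edge. So distinct slots on the same edge have distinct ranks.

Take the cyclic orders and runs of Lemma \ref{lm:runs}. A run between two cells gives a link of the one whose relator has the larger number, or of both if the numbers agree. A run between a cell and $\lambda$ gives a link of the cell. Let $t(f)$ be the number of links of $f$, and let $\phi(f)$ be the number of positions they force. Then $\sum_ft(f)\leq232M$.

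Every slot having a neighbour of lower rank is forced. Consider an edge with $w\geq2$ slots. The slots without a neighbour of lower rank are pairwise nonadjacent in the cyclic order, so at least $w/2$ slots are forced. Therefore
\[
\sum_{f\in Y}\phi(f)\geq\frac12\cov(Y,\lambda).
\]

Define the cost $c(f)$ as in \eqref{eq:cost}. For each $j$, choose a cell of least cost among those labelled by the $j$-th relator, and call its cost $c_j$. The links of the chosen cells form a realized pattern. With $\mu_{h+1}=0$, summation by parts gives
\[
\sum_{f\in Y}c(f)\geq\sum_j\mu_jc_j=\sum_j(\mu_j-\mu_{j+1})(c_1+\dots+c_j)\geq0.
\]
The left hand side is at most $M\log_qN-\frac12\cov(Y,\lambda)+233\kappa M$, and the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:A} b)]
By Theorem \ref{th:tame}, the presentation is tame w.o.p. Take $\eta=\frac12$ and $B=\lceil(2l)^{K_0}\rceil$. There is an absolute constant $K$ such that $233\kappa\leq K\log_ql$ for all large $l$. If $N\leq q^{l/4}/l^K$, then
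\[
2\log_qN+466\kappa\leq\frac l2\leq m-\eta.
\]
By Proposition \ref{pr:sparse} the presentation is w.o.p.\ $(\eta,B)$-sparse, and Theorem \ref{th:walls} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:B} b)]
Here $l=k$ and $d<d_k\leq\frac38$, so the presentation is tame w.o.p. The assumption says that $2dk<m$. Fix $0<\eta\leq1$ with $2dk<m-\eta$, and let $B=\lceil(k/\eta)^{K_0}\rceil$. As $n\to\infty$ we have $\kappa\to0$. By Proposition \ref{pr:sparse} the presentation is w.o.p.\ $(\eta,B)$-sparse, and Theorem \ref{th:walls} applies again.
\end{proof}

The constant $K$ obtained above is large, and we have not tried to optimize it. We expect that the true order of the threshold is $(2n-1)^{l/4}/l$, so that Theorem \ref{th:A} a) is optimal up to the constant factor. We have not been able to prove this.

\end{document}
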